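\documentclass[onecolumn,amsmath,amssymb]{revtex4}
\newtheorem{theorem}{Theorem}

\begin{document}

\title{Equilibrium states and uniqueness of the vortex in the liquefaction of coherent gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find all the zero-temperature equilibrium states of a two-dimensional coherent gas with
focusing cubic and defocusing quintic nonlinearities, without assuming any symmetry or any
behavior at infinity. Below the coexistence value of the chemical potential, only the vacuum
minimizes the grand potential. Above it, the minimizers are the uniform liquid and a single
circular vortex of charge $\pm1$. At coexistence, the vacuum and the flat interface are
minimizers as well, and there are no others. The central step is a monotonicity formula which
survives the negative compressibility of the vortex core. It shows that the circular vortex is
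the only stationary state of unit charge and finite potential energy, whether minimizing or
not. This uniqueness holds down to the coexistence point and fails just below it. We also prove
that the vortex is stable for all times under the nonlinear evolution.
\end{abstract}

\maketitle

\section{Introduction}

A laser beam in a medium whose refractive index first rises and then falls with the intensity
obeys the same cubic-quintic (CQ) Schr\"odinger equation as a flat Bose-Einstein condensate with
two-body attraction and three-body repulsion. Novoa, Michinel, Tommasini and Rodas-Verde
\cite{novoa08} argued that this equation describes a gas-liquid transition at zero temperature,
governed by the minimization of the grand potential. They located the transition at the chemical
potential $\mu_{eq}$ where a plane wave has zero pressure, and they computed the pressure of the
solitons numerically. In simulations with gain and loss they saw a liquid form, containing
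long-lived vortices. Their analysis leaves open which fields actually minimize the grand
potential.

Later work has dealt mostly with bright solitons. They obey a Young-Laplace law when they are
large \cite{novoa09} and they are unique and nondegenerate \cite{lewin20}. The dependence of
their norm on the chemical potential has been analyzed very recently \cite{mass}. There are also
rigorous results on the stability of one-dimensional kinks \cite{holmer} and on the
sharp-interface limit for potentials with continuous families of minima \cite{lin12}. Vortices
on the CQ liquid background have been studied numerically \cite{dark}.

For a purely repulsive cubic gas the minimizers are known. By theorems of Brezis, Merle and
Rivi\`ere \cite{bmr}, Shafrir \cite{shafrir}, Mironescu \cite{mironescu} and Sandier
\cite{sandier}, they are the constants and the circular vortices of charge $\pm1$. Gravejat,
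Pacherie and Smets \cite{gps} proved that these vortices are dynamically stable. Their minimality
in a disc was established this year \cite{disc}, and Lewin and Nam \cite{lewinnam} have
constructed minimizing vortices for nonlocal interactions at low density. Mironescu's proof of
circular symmetry uses the convexity of the interaction energy as a function of the density. A
gas that liquefies does not have this property, and the core of a vortex sweeps through all the
densities at which it fails.

In this work we remove that obstacle for the CQ model. We add a correction to Mironescu's
identity and control it with a new differential inequality for the vortex profile. This gives
uniqueness of the vortex for all $\mu\ge\mu_{eq}$, and we show that the threshold is sharp
(Theorem~\ref{t1}). We then list all the minimizers of the grand potential for every $\mu$
(Theorem~\ref{t2}) and deduce the nonlinear stability of the vortex (Theorem~\ref{t3}). No
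numerical input is used.

\section{Mathematical analysis}

The model of Ref.~\cite{novoa08} is
\begin{equation}
i\frac{\partial\Psi}{\partial\eta}+\frac12\nabla_\perp^2\Psi
+\gamma|\Psi|^2\Psi-\delta|\Psi|^4\Psi=0,\qquad \gamma,\delta>0,
\end{equation}
where $\eta$ is the propagation distance or the time. Put
\[
n_{eq}=\frac{3\gamma}{4\delta},\qquad \mu_{eq}=-\frac{3\gamma^2}{16\delta},\qquad
\nu=\frac{\mu-\mu_{eq}}{|\mu_{eq}|}.
\]
We write $\Psi=\sqrt{n_{eq}}\,e^{-i\mu\eta}u$, set $t=|\mu_{eq}|\eta$, and measure lengths in
units of $(2|\mu_{eq}|)^{-1/2}$. Then
\begin{equation}\label{nls}
iu_t+\Delta u=V'(|u|^2)u,\qquad V(\rho)=\rho(1-\rho)^2-\nu\rho+p,
\end{equation}
where the constant $p$ is chosen so that $\min_{\rho\ge0}V=0$. For $\nu>-1/3$ the upper (liquid)
branch of plane waves has density $\ell=(2+\sqrt{1+3\nu})/3$. If $\nu\le0$ then $p=0$. If
$\nu\ge0$ then $\ell\ge1$, $p=2\ell^2(\ell-1)$, and
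\begin{equation}\label{fact}
V(\rho)=(\rho-\ell)^2(\rho+2\ell-2),\qquad V'(\rho)=(\rho-\ell)(3\rho+3\ell-4).
\end{equation}
For every $\nu$ the second derivative $V''=6\rho-4$ is negative when $\rho<2/3$.

Stationary states are the smooth solutions on the whole plane of
\begin{equation}\label{stat}
\Delta u=V'(|u|^2)u .
\end{equation}
If $|u|$ has a positive limit at infinity, the \emph{charge} of $u$ is its winding number on
large circles.

\begin{theorem}\label{t1}
Let $\nu\ge0$. Equation \eqref{stat} has a solution $U=f(r)e^{i\theta}$ in which $f$ increases
from $0$ to $\sqrt\ell$ and $\ell-f^2=O(r^{-2})$. Every solution of charge $\pm1$ with
$|u|^2-\ell\in L^2(\mathbb R^2)$ equals $U$ or $\bar U$, up to a translation and a constant
phase. For all sufficiently small $\nu<0$ this uniqueness fails: there are at least two such
profiles $f$.
\end{theorem}

We write $A=|u|$, and $a\cdot b=\mathrm{Re}(a\bar b)$ for complex numbers. The symbol $\oint$ is
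the integral with respect to arc length over the boundary of the disc $B_R$, and $\partial_\tau$
is the derivative along that circle. The letters $C,c$ denote positive constants independent of
$R$.

Two general facts will be used throughout. First, every solution satisfies $A^2\le\ell_*$, where
$\ell_*=\ell$ for $\nu\ge0$ and $\ell_*=1$ for $\nu<0$. Indeed, $g=A^2-\ell_*$ obeys
$\Delta g\ge6g^2$ where it is positive. The maximum principle gives $g\le4R^2/(R^2-r^2)^2$ in
$B_R$, and we let $R\to\infty$. By elliptic estimates all derivatives of $u$ are then bounded.
Second, multiplying \eqref{stat} by $r\partial_ru$ gives the Pohozaev identity
\begin{equation}\label{poh}
2\int_{B_R}V=R\oint\left(|\partial_\tau u|^2-|\partial_ru|^2+V\right).
\end{equation}

\emph{Circular vortices.}
We use shooting, as in the cubic case \cite{shoot}. Let $\nu>-1/3$ and let $f$ solve
\begin{equation}\label{ode}
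f''+\frac{f'}r-\frac f{r^2}=V'(f^2)f,\qquad f(0)=0,\quad f'(0)=k>0.
\end{equation}
Say that $f$ \emph{overshoots} if $f'>0$ up to and including a radius where $f^2=\ell$. Say that
it \emph{turns} if $f'$ vanishes before $f^2$ reaches $\ell$. At the first zero of $f'$ we have
$f''<0$, because $f''=0$ would give $f'''=-2f/r^3<0$ and hence $f'<0$ just before. By
\eqref{ode}, this zero cannot occur at $f^2=\ell$. Thus the two behaviors define disjoint open
sets of parameters $(k,\nu)$, and for all other parameters $f'>0$ and $f^2<\ell$ on $(0,\infty)$.

In this third case $f^2$ tends to a positive zero of $V'$. It cannot be the smaller zero, since
below it $(rf')'>0$, which would make $f$ unbounded. So $f^2\to\ell$. As $V''(\ell)>0$, the
function $g=\sqrt\ell-f$ satisfies $-\Delta g+cg\le Cr^{-2}$ for large $r$, and comparison with a
multiple of $r^{-2}$ gives $g=O(r^{-2})$. The third case therefore consists of vortex profiles.

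Large slopes overshoot, because $f(y/k)\to y$ in $C^1_{loc}$ as $k\to\infty$. For small slopes we
use the radial form of \eqref{poh},
\begin{equation}\label{pohr}
r^2f'^2=f^2+r^2V-2\int_0^rV\,r\,dr .
\end{equation}
It gives $f'^2\le f^2/r^2+V$. Suppose that $\nu\ge0$ and that $f$ does not turn. Then
\eqref{pohr} also gives $2\int Vr\,dr\le\ell$, the integral being taken until $f^2$ reaches
$\ell$, or to infinity. On the other hand, $V\ge c$ while $f^2$ climbs from $\ell/2$ to
$3\ell/4$, and $f'$ is bounded there for $r\ge1$. Hence
\begin{equation}\label{core}
f^2\text{ reaches }\ell/2\text{ at a radius at most }C,
\end{equation}
uniformly for bounded $\nu\ge0$. This is impossible for small $k$, so small slopes turn. By
connectedness some slope gives a vortex.

Now fix a slope $k_1$ that turns for $\nu=0$. It still turns for small $\nu<0$. For such $\nu$,
however, very small slopes overshoot. To see this, note that $(rf')'>0$ as long as $f\le1/2$, so
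$f$ increases to $1/2$ at a radius $r_k$, and $r_k\to\infty$ as $k\to0$. Along any sequence
$k\to0$, a subsequence of $f(r_k+\cdot)$ converges to a solution of $g''=V'(g^2)g$ with
$g(0)=1/2$, which is nonnegative and nondecreasing on the negative half-line. It tends to $0$ at
$-\infty$, so $g'^2=V(g^2)\ge|\nu|g^2$. Thus $g$ reaches $\sqrt\ell$ with positive slope
throughout, and so does $f$ for small $k$. There is consequently one vortex with $k<k_1$ and
another with $k>k_1$. This proves the last sentence of Theorem~\ref{t1}.

\emph{A lower bound for the slope of the profile.}
For the rest of this section $\nu\ge0$ and $f$ is a fixed vortex profile. Let a dot denote
$r\partial_r$, and put $\rho=f^2$ and $\kappa=rf'/f>0$. Then
\begin{equation}\label{ric}
\dot\rho=2\kappa\rho,\qquad \dot\kappa=1-\kappa^2+r^2V'(\rho).
\end{equation}
The key estimate is
\begin{equation}\label{key}
\kappa^2+\frac\kappa2>z^2\quad\text{for all }r>0,\qquad z=r\max(1-\rho,0).
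\end{equation}
To prove it, introduce
\begin{align*}
X&=\dot\kappa+2\kappa(1-\kappa)=(1-\kappa)(1+3\kappa)+r^2V'(\rho),\\
L&=r^2\rho\,(6\rho-4)-h(\kappa),\qquad h(\kappa)=(1-\kappa)^2(1+6\kappa)/\kappa .
\end{align*}
From \eqref{ric} we get $\dot X=(4-6\kappa)X+2\kappa L$. Moreover
\[
h'=-\frac{(1-\kappa)(12\kappa^2+\kappa+1)}{\kappa^2},\qquad
(2+4\kappa)h+2\kappa(1-\kappa)h'=14(1-\kappa)^2 .
\]
With the weight $\omega=\rho^3/r^4$, these relations give the system
\begin{align}
r\partial_r(\omega X)&=2\kappa\,\omega L,\label{sysX}\\
\dot L&=(2+4\kappa)L-h'(\kappa)X+14(1-\kappa)^2+8\kappa r^2\rho .\label{sysL}
\end{align}

We claim that $X<0$ for all $r>0$. We have $\omega X\to0$ as $r\to0$, and $L<0$ while
$\rho<2/3$. So $X<0$ as long as $\rho\le2/3$. Suppose that $X$ has a first zero $r_1$. Then
$L(r_1)\ge0$ by \eqref{sysX}. For $r\ge r_1$ we have $2/3<\rho<\ell$, so $V'<0$ by \eqref{fact}
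and
\[
X<(1-\kappa)(1+3\kappa)\le4/3 .
\]
In this range $X\ge0$ therefore implies $\kappa<1$ and $h'<0$. By \eqref{sysL},
$\dot L(r_1)>0$, so $L$ and $X$ are positive just beyond $r_1$. While both are positive,
\eqref{sysX} and \eqref{sysL} show that $L$ and $\omega X$ increase. Hence $\omega X$ is positive
and increasing on $(r_1,\infty)$. This contradicts $\omega X\le4\ell^3/(3r^4)$ and proves the
claim.

Next let $Q=\rho r^{-2}(\kappa^2+\kappa/2)-\rho(1-\rho)^2$. By \eqref{ric},
\[
\dot Q=\frac{\rho X}{2r^2}-2\nu\kappa\rho<0 .
\]
If $\nu>0$, then $Q>0$ at the radius where $\rho=1$. If $\nu=0$, then $Q$ has a nonnegative limit
at infinity. In both cases $Q>0$ wherever $\rho<1$, which proves \eqref{key}. We also have
$r\partial_r(\kappa r^2/\rho)=r^2X/\rho<0$, so $\kappa=O(r^{-2})$ at infinity.

\emph{The far field.}
Let $u$ be any solution with $A^2-\ell\in L^2$. We adapt the argument of Ref.~\cite{bmr}. Since
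$\nabla u$ is bounded, $A^2\to\ell$. For $r\ge R_0$ we may thus assume $A^2\ge0.9\,\ell$ and
write $u=Ae^{i(d\theta+\phi)}$, where $d$ is the charge and $\phi$ is single valued. Multiplying
\eqref{stat} by $u$, and using $|V'|\le C(\ell-A^2)$ and the Cauchy-Schwarz inequality, we get
$\int_{B_R}|\nabla u|^2\le CR$. Hence $D(R)=\int_{R_0<r<R}|\nabla\phi|^2\le CR$.

The current $\mathrm{Im}(\bar u\nabla u)$ is divergence free in the whole plane, so its flux
through every circle vanishes. Integrating it against $\nabla\phi$ gives
\[
\int_{R_0<r<R}A^2|\nabla\phi|^2
=d\int_{R_0<r<R}(\ell-A^2)\frac{\phi_\theta}{r^2}
+\oint A^2\phi_r\,(\phi-\langle\phi\rangle)+\text{const},
\]
where $\langle\phi\rangle$ is the mean on $\partial B_R$. The first term on the right is at most
$C\sqrt D$. By Wirtinger's inequality the second is at most $\ell RD'/2$. Thus
$0.8D\le RD'/2+C$. If $D$ were unbounded it would grow at least like $R^{3/2}$, so it is bounded.

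The function $g=\sqrt\ell-A\ge0$ is bounded and square integrable. For $r\ge R_0$ it satisfies
$-\Delta g\le C(r^{-2}+|\nabla\phi|^2)$, because $V'\le0$ there. Multiplying by $g$ times the
square of a cutoff shows that $\nabla A\in L^2$. There are therefore radii $R_j\to\infty$ along
which
\begin{equation}\label{far}
R_j\oint\left(|\nabla A|^2+|\nabla\phi|^2+(\ell-A^2)^2\right)\to0 .
\end{equation}
In particular, \eqref{poh} gives $\int V=\pi\ell d^2$. If $d=0$, then $A^2\equiv\ell$, so $u$ is
bounded and harmonic, and hence constant.

\emph{The monotonicity formula.}
Let now $d=\pm1$. Then $u$ has a zero, which we move to the origin. Following Mironescu
\cite{mironescu}, set $w=u/f$ and $s=|w|^2$. With $Y=r^2\rho(1-\rho)$, Eq.~\eqref{stat} becomes
\[
\ddot w+2\kappa\dot w+w_{\theta\theta}+w=r^2\left[V'(\rho s)-V'(\rho)\right]w
=\frac{\partial\mathcal B}{\partial s}\,w,\qquad
\mathcal B=(1-s)^2\left(r^2\rho^2s-2Y\right).
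\]
Multiplying by $2\dot w$ and integrating in $\theta$, we obtain
\[
r\partial_r\int_0^{2\pi}\left(|w_\theta|^2-|w|^2-|\dot w|^2+\mathcal B\right)d\theta
=\int_0^{2\pi}\left(4\kappa|\dot w|^2+(2+4\kappa)|\xi|^2-2\dot Y(1-s)^2\right)d\theta,
\]
where $\xi=r\rho(1-s)w$. For a repulsive cubic gas the corresponding right-hand side is
nonnegative term by term. Here the last term has the wrong sign in the core.

To repair it, let $Y_\pm=\max(\pm Y,0)$ and add $2Y_+(1-s)^2$ to the integrand on the left. This
defines
\begin{equation}
J(r)=\int_0^{2\pi}\left[|w_\theta|^2-|w|^2-|\dot w|^2
+(1-s)^2\left(r^2\rho^2s+2Y_-\right)\right]d\theta .
\end{equation}
Since $Y_+=r\rho z$, we have, except at the radius where $\rho=1$,
\begin{equation}\label{mono}
\dot J=\int_0^{2\pi}\left[4\kappa|\dot w|^2-8z\,\xi\cdot\dot w+(2+4\kappa)|\xi|^2
+2\dot Y_-(1-s)^2\right]d\theta .
\end{equation}
The function $Y_-=r^2\rho\max(\rho-1,0)$ is nondecreasing. The quadratic form in $(\dot w,\xi)$
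is positive definite when $16z^2<4\kappa(2+4\kappa)$, and this is exactly \eqref{key}. Hence $J$
is nondecreasing.

As $r\to0$, Taylor expansion of $u$ gives $\dot w\to0$ and
$w\to\alpha e^{i\theta}+\beta e^{-i\theta}$, together with its $\theta$-derivative, for some
constants $\alpha,\beta$. So $J\to0$. At infinity, \eqref{far} and the bounds
$\kappa,\ \ell-\rho=O(r^{-2})$ give $J(R_j)\to2\pi(d^2-1)=0$. Therefore $J\equiv0$, and
\eqref{mono} forces $\dot w=\xi=0$. Thus $w=\alpha e^{i\theta}+\beta e^{-i\theta}$ everywhere,
and $|w|=1$ because $w$ is continuous and not identically zero. It follows that $\alpha\beta=0$.
This completes the proof of Theorem~\ref{t1}.

\section{Thermodynamic model}

The grand potential whose critical points are the stationary states is
\[
\Omega=\int\left(\tfrac12|\nabla_\perp\Psi|^2-\tfrac\gamma2|\Psi|^4
+\tfrac\delta3|\Psi|^6-\mu|\Psi|^2\right)dx\,dy .
\]
On a disc it equals, up to a positive factor and a term proportional to the area,
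\[
E(u;R)=\int_{B_R}\left(|\nabla u|^2+V(|u|^2)\right).
\]
We call $u\in H^1_{loc}(\mathbb R^2;\mathbb C)$ an \emph{equilibrium state} if
$E(u;R)\le E(v;R)$ for every $R$ and every $v$ equal to $u$ on $\partial B_R$. The perturbations
may have any size. This is the usual notion of a ground state of an infinite system
\cite{bmr,lewinnam}. Such a state is a smooth solution of \eqref{stat}.

\begin{theorem}\label{t2}
Up to translations, rotations, reflections and a constant phase, the equilibrium states are
exactly the following.
\begin{enumerate}
\item For $\mu<\mu_{eq}$: the vacuum $u=0$.
\item For $\mu=\mu_{eq}$: the vacuum, the liquid $u=1$, the vortex $U$, and the flat interface
$q(x)=(1+e^{-2x})^{-1/2}$.
\item For $\mu>\mu_{eq}$: the liquid $u=\sqrt\ell$ and the vortex $U$.
\end{enumerate}
\end{theorem}

We first show that there are no other states, and then that those listed are minimizers. Let $u$
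be an equilibrium state. Write $E(R)=E(u;R)$, so that $E'(R)=\oint(|\nabla u|^2+V)\le CR$. All
radii below are at least $4$.

\emph{Two constructions.}
Let $v$ be a field on $B_R$ with $|v|^2\le\ell_*$, and let $0<\epsilon\le1$. Shrink $v$ to
$B_{R-\epsilon}$, which in two dimensions does not raise its energy. Fill the remaining ring by
interpolating linearly in $r$ between the boundary values of $v$ and $u$. Since $\sqrt V$ is a
Lipschitz function of the field on this range, minimality gives
\begin{equation}\label{glue}
E(R)\le E(v;R)+C\epsilon\Big(E'(R)+\oint|\partial_\tau v|^2\Big)+\frac C\epsilon\oint|u-v|^2 .
\end{equation}
Unless stated otherwise we use it with $\epsilon=1$.

Next let $g$ be given on $\partial B_R$, with $|g|\le1$ and $e=\oint|\partial_\tau g|^2$. We
claim that there is a field $F$ on $B_R$ with $|F|\le1$ such that
\begin{gather}
G(F):=\int_{B_R}|\nabla F|^2+\mathrm{area}\{|F|<1\}\le C\big(1+\sqrt{Re}\,\log R\big),\label{ext}\\
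|F-g|\le C(1-|g|)\ \text{ on }\partial B_R,\qquad \oint|\partial_\tau F|^2\le Ce\log R .\nonumber
\end{gather}
We use the averaged projection of Ref.~\cite{hkl}. The harmonic extension $H$ of $g$ has
$|H|\le1$ and, in terms of Fourier coefficients,
$\int|\nabla H|^2=2\pi\sum|n||g_n|^2\le\sqrt{2\pi Re}$. For $|a|<1/4$ let $\Pi_a$ be the
projection from the point $a$ onto the unit circle, and put $F=\min(1,R|H-a|)\,\Pi_a(H)$. The
pointwise bound holds because $\Pi_a$ fixes the unit circle and is Lipschitz near it. Each
derivative of $F$ is at most $C\min(R,|H-a|^{-1})$ times the same derivative of $H$, and the
average over $a$ of the square of this factor is at most $C\log R$. The average of
$\mathrm{area}\{|H-a|<1/R\}$ is at most $C$. By Chebyshev's inequality some $a$ satisfies all the
bounds.

\emph{Below coexistence.}
If $\nu<0$ then $|u|^2\le V/|\nu|$, and \eqref{glue} with $v=0$ gives $E\le CE'$. So $E$ either
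vanishes or grows exponentially. Since $E\le CR^2$, we have $u=0$.

\emph{States with a single phase.}
Let $\nu\ge0$. Taking $v=\sqrt\ell$ in \eqref{glue} gives $E(R)\le CR$. On a circle where
$(\sqrt\ell-A)^2\le CV$, we take instead $g=u/\sqrt\ell$ and $v=\sqrt\ell F$. This gives
\begin{equation}\label{log}
E(R)\le C\big(1+\sqrt{RE'(R)}\,\log R\big).
\end{equation}
For $\nu>0$ every circle is of this kind, by \eqref{fact}.

For $\nu=0$, the bound on $\nabla u$ provides $\epsilon_0>0$ such that $A$ omits the value $1/2$
on every circle with $E'\le\epsilon_0$. If $A>1/2$ on such a circle, \eqref{log} applies. If
$A<1/2$, the choice $v=0$ gives $E\le CE'$, and \eqref{log} again holds. Suppose that there are
arbitrarily large radii with $E'\le\epsilon_0$. Given $R$ with $E'(R)>\epsilon_0$, let $R'>R$ be
the next such radius. Then
\[
E(R)+\epsilon_0(R'-R)\le E(R')\le C\sqrt{R'}\log R' .
\]
For large $R$ this forces $R'\le2R$, so \eqref{log} holds at $R$ as well. Thus \eqref{log} holds
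for all large $R$ unless
\begin{equation}\label{two}
\nu=0\quad\text{and}\quad E'(R)>\epsilon_0\ \text{ for all large }R .
\end{equation}
We postpone case \eqref{two}.

If $E$ is unbounded, \eqref{log} gives $E'/E^2\ge c/(R\log^2R)$ for large $R$. Integrating from
$R$ to infinity yields $E(R)\le C\log R$, the analogue of Sandier's bound \cite{sandier}. In all
cases, then, $RE'(R)$ is bounded along a sequence of radii. By \eqref{poh}, $V$ is integrable,
and so it tends to zero at infinity. If $\nu=0$ and $A\to0$, then $E\le CE'\to0$ along that
sequence, and $u=0$. Otherwise $A^2\to\ell$ and $A^2-\ell\in L^2$. After a conjugation, the
charge is some $d\ge0$.

We exclude $d\ge2$ by splitting the vortex, as in Ref.~\cite{shafrir}. The far-field estimates
give $E(R)=(2\pi\ell d^2+o(1))\log R$. Take $R=R_j$ and, with $\zeta=x+iy$, use in $B_{R/2}$ the
field
\[
\sqrt\ell\,e^{i\langle\phi\rangle}\prod_{m=1}^d\frac{\zeta-\zeta_m}{\max(1,|\zeta-\zeta_m|)},
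\qquad \zeta_m=\frac R4e^{2\pi im/d}.
\]
Its energy is $2\pi\ell d\log R+O(1)$. On $\partial B_{R/2}$ its phase is
$d\theta+\langle\phi\rangle$ plus a smooth periodic function independent of $R$. Interpolating
its modulus and phase linearly in $r$ to those of $u$ on $\partial B_R$ costs $O(1)$, by
\eqref{far}. Hence $d^2\le d$. If $d=0$, then $u$ is constant. If $d=1$, it is the vortex by
Theorem~\ref{t1}.

\emph{States with two phases: the length of the interface.}
Assume \eqref{two}, so that $\ell=1$ and $cR\le E(R)\le CR$ for large $R$. Let
$\Phi(\lambda)=\lambda^2-\lambda^4/2$. As in the theory of scalar interfaces \cite{modica}, every
field satisfies
\begin{equation}\label{mm}
|\nabla v|^2+V(|v|^2)\ge|\nabla\Phi(|v|)| .
\end{equation}
For the interface $q$ there is equality, and its energy per unit length is $\Phi(1)=1/2$. By
\eqref{mm}, the energy of $u$ on an arc is at least $\int N(\lambda)\,d\Phi(\lambda)$, where
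$N(\lambda)$ counts the points of the arc with $A=\lambda$. We also note that if $0\le b\le1$ has
bounded gradient and $|F|\le1$, then
\begin{equation}\label{prod}
E(bF;R)\le E(b;R)+CG(F).
\end{equation}
Indeed, $|\nabla(bF)|^2=|\nabla b|^2+b^2|\nabla F|^2$ almost everywhere on $\{|F|=1\}$, and
elsewhere the energy density is at most $C(1+|\nabla F|^2)$.

Fix $M$ and consider a circle with $E'(R)\le M$. Since $\Phi(0.9)-\Phi(0.1)>0.47$, the
restriction of $A$ to the circle has a regular value $\lambda\in(0.1,0.9)$ with
$N=N(\lambda)\le M/0.47$. The number $N$ is even. The circle splits into liquid arcs, where
$A>\lambda$, and gas arcs. If $\chi$ is the indicator function of the liquid arcs, then
\begin{equation}\label{chi}
\oint(A-\chi)^2\le C\oint V\le CM .
\end{equation}
Add up the lengths of the chords of the liquid arcs, do the same for the gas arcs, and let
$\Lambda\le\pi R$ be the smaller sum. In the first case, place a copy of $q$ along each chord
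with its liquid side facing the arc, and let $b$ be the maximum of these copies. In the second
case, let the gas sides face the arcs and take the minimum. If $N=0$, put $\Lambda=0$ and let $b$
be the constant $\chi$.

Moving a line by a distance $y$ changes its chord by at most $C\sqrt{Ry}$, and the part of the
circle within distance $y$ of a line has length at most $C\sqrt{Ry}$. Since $q$ approaches its
limits exponentially,
\[
E(b;R)\le\Lambda/2+O(\sqrt R),\qquad
\oint\left(|\partial_\tau b|^2+(b-\chi)^2\right)=O(\sqrt R).
\]
Take $F$ from \eqref{ext} with $g=u$, so that $G(F)=O(\sqrt R\log R)$. On the circle we have
$|bF-u|\le|b-\chi|+C|A-\chi|$. Therefore \eqref{glue} with $v=bF$, together with \eqref{prod},
gives
\begin{equation}\label{chord}
E(R)\le\Lambda/2+o(R)\qquad\text{whenever }E'(R)\le M .
\end{equation}

Because $E\le CR$, some $M$ admits arbitrarily large such radii. Then \eqref{chord} implies
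$\liminf E'\le\pi/2<1.8$, and we may take $M=1.8$. Now $N\le2$ and $\Lambda\le2R$, so
$E(R)\le R+o(R)$ on these circles. The same bound follows for every other radius $R$, since
$E(R)\le E(R')-1.8(R'-R)$ when $R'$ is the next radius with $E'\le1.8$.

On a large circle with $E'\le1.8$, \eqref{chord} and $E\ge cR$ show that there is exactly one
liquid arc and one gas arc, each of length at least $cR$. By \eqref{chi}, $\min A\to0$ and
$\max A\to1$ on these circles. Hence $E'(R)\ge1-o(1)$ for all large $R$. Combined with the upper
bound on $E$, this gives $\int_0^R|E'-1|=o(R)$. For each $\epsilon>0$ the set
\[
S_\epsilon=\{R:\ E'(R)\le1+\epsilon^2\}
\]
therefore fills a fraction of $(R,2R)$ that tends to one.

\emph{States with two phases: absence of currents.}
We now show that the kinetic energy of the flow,
\[
K(R)=\int_{B_R}\left(|\nabla u|^2-|\nabla A|^2\right)=E(R)-E(A;R),
\]
vanishes. Fix $0<\epsilon<1/20$ and take a large $R\in S_\epsilon$. Constants that depend on
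$\epsilon$ will carry it as a subscript.

Some regular value $\lambda'\in(\epsilon,2\epsilon)$ has $N(\lambda')=2$. Otherwise we would have
$E'\ge1-o(1)+2[\Phi(2\epsilon)-\Phi(\epsilon)]>1+\epsilon^2$. So $I=\{A>\lambda'\}$ is a single
arc, and by \eqref{chi} the complementary arc $I'$ has length at least $cR$. The energy on $I$ is
at least $1-8\epsilon^2-o(1)$. This leaves at most $10\epsilon^2$ on $I'$, so
$\int_{I'}A^2\le C\epsilon^2$.

Write $u=Ae^{i\varphi}$ on $I$, and continue $\varphi$ linearly across $I'$ to a single-valued
continuous function on the circle. We have $A\ge\epsilon$ on $I$ and $A\le2\epsilon$ on $I'$. For
almost every such $R$ it follows that
\[
\oint|\partial_\tau\varphi|^2\le\frac{CK'(R)}{\epsilon^2},\qquad
\oint|\partial_\tau(Ae^{i\varphi})|^2\le C,\qquad
\oint|Ae^{i\varphi}-u|^2\le C\epsilon^2 .
\]
Let $F$ be any field with $|F|\le1$ and boundary value $e^{i\varphi}$. Apply \eqref{glue} to
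$v=AF$ with a ring of width $\epsilon$. By \eqref{prod} we get $K(R)\le CG(F)+C\epsilon$.

We make two choices of $F$. The first is given by \eqref{ext}. The second is
$e^{i\tilde\varphi}$, where $\tilde\varphi$ is the harmonic extension of $\varphi$, and it has
$G\le R\oint|\partial_\tau\varphi|^2$. For almost all large $R\in S_\epsilon$ we obtain
\begin{equation}\label{K}
K\le C_\epsilon\big(1+\sqrt{RK'}\,\log R\big),\qquad K\le C_\epsilon RK'+C\epsilon .
\end{equation}
Suppose that the nondecreasing function $K$ is unbounded. Integrating $K'/K^2$ over
$S_\epsilon\cap(R,2R)$, the first inequality gives $K\le C_\epsilon\log^2R$. Integrating $K'/K$
over the same set, the second gives $K(2R)\ge(1+c_\epsilon)K(R)$. These bounds are incompatible,
so $K$ is bounded. Then $RK'\to0$ along a sequence in $S_\epsilon$, and \eqref{K} gives
$K(\infty)\le C\epsilon$. Since $\epsilon$ is arbitrary, $K\equiv0$.

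The phase of $u$ is thus constant on an open set. By analyticity, $u$ is real after
multiplication by a constant phase. We now use a known result \cite{degiorgi}: a bounded real
solution of $\Delta u=g(u)$ in the plane, with $g$ smooth and with nonnegative second variation,
depends on a single Cartesian coordinate. Since $cR\le E(R)\le CR$, this one-dimensional solution
has finite, nonzero energy per unit length. Hence $u'^2=u^2(1-u^2)^2$, and $u$ is the interface
$q$ up to the symmetries.

\emph{The listed states are minimizers.}
The constants in the list have zero energy. For the interface, \eqref{mm} gives
$E(v;R)\ge\int_{B_R}\partial_x\Phi(|v|)$. The right-hand side depends only on the boundary values
of $v$, and for those of $q$ it equals $E(q;R)$.

For the vortex, it suffices by the first part of the proof to produce an equilibrium state that
has a zero and does not vanish identically. Let $\nu>0$ and $\mathbf a=\pi n^{-2}(-y,x)$. Minimize
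$\int(|(\nabla-i\mathbf a)v|^2+V)$ over a square of side $n$, among fields on the plane that
satisfy
\[
v(x+n,y)=e^{i\pi y/n}v(x,y),\qquad v(x,y+n)=e^{-i\pi x/n}v(x,y).
\]
A smooth minimizer exists, and truncation of the modulus shows that $|v|^2\le\ell$. It has a
zero, since otherwise its phase would wind by $2\pi$ around the square. A translation and a
linear change of phase move this zero to the origin and restore the form of $\mathbf a$. The
resulting field minimizes the same functional in $B_{n/2}$ for its own boundary values.

As $n\to\infty$ we have $\mathbf a\to0$ locally. By elliptic estimates a subsequence converges in
$C^1_{loc}$ to an equilibrium state that vanishes at the origin. This state is not the liquid, so
it is a vortex. Thus $U$ is an equilibrium state for every $\nu>0$. Finally let $\nu\downarrow0$.
A subsequence of these vortices converges in $C^1_{loc}$ to an equilibrium state for $\nu=0$. It
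vanishes at the origin, and by \eqref{core} it is not the vacuum. This completes the proof of
Theorem~\ref{t2}.

In the original units, every equilibrium state therefore has bulk pressure $n_{eq}|\mu_{eq}|\,p$.
Its mean density is $0$ for $\mu<\mu_{eq}$ and $n_{eq}\ell$ for $\mu>\mu_{eq}$, with a jump of
$n_{eq}$ at the transition. The two phases coexist only at $\mu_{eq}$, across one straight
interface of tension $n_{eq}\sqrt{2|\mu_{eq}|}/4$. Bright solitons, bubbles and vortex-antivortex
pairs never minimize the grand potential.

\section{Persistence of the vortex in the presence of perturbations}

We turn to the evolution \eqref{nls} with $\nu\ge0$ and $u=U+v$, where $v\in H^1(\mathbb R^2)$.
The excess grand potential is
\[
\mathcal E(v)=\int\left(|\nabla v|^2+V(|U+v|^2)-V(|U|^2)-2V'(|U|^2)\,U\cdot v\right).
\]
Its potential part is a polynomial in $v,\bar v$ with terms of degrees two to six, bounded smooth
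coefficients and leading term $|v|^6$. So $\mathcal E$ is a $C^1$ functional on $H^1$. If $v$ is
supported in $B_R$, integration by parts gives $\mathcal E(v)=E(U+v;R)-E(U;R)$. By
Theorem~\ref{t2} and density, $\mathcal E\ge0$ on $H^1$.

The standard local theory for polynomial nonlinearities in two dimensions \cite{cauchy} provides
a solution $v(t)$ that is continuous in $H^1$, conserves $\mathcal E$, and exists as long as its
$H^1$ norm stays finite. We have
\[
\mathcal E\ge\|\nabla v\|_2^2+\tfrac12\|v\|_6^6-C\|v\|_2^2,\qquad
\left|\frac d{dt}\|v\|_2^2\right|\le C\left(\|v\|_2^2+\|v\|_6^6\right).
\]
By Gronwall's inequality the solution is therefore global.

Let $\|\cdot\|_{\mathbf x}$ be the $H^1$ norm on the unit disc centered at $\mathbf x$, and
define
\[
\mathcal D_{\mathbf y}(u)=\sup_{\mathbf x}\,\min_{\alpha\in\mathbb R}
\|u-e^{i\alpha}U(\cdot-\mathbf y)\|_{\mathbf x},\qquad
\mathcal D(u)=\inf_{\mathbf y}\mathcal D_{\mathbf y}(u).
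\]
A field with small $\mathcal D$ looks everywhere like one vortex with a single center, apart from
a slowly varying phase.

\begin{theorem}\label{t3}
Let $\mu\ge\mu_{eq}$. For every $\epsilon>0$ there is $\epsilon'>0$ such that
$\|u(0)-U\|_{H^1}<\epsilon'$ implies $\mathcal D(u(t))<\epsilon$ for all $t\in\mathbb R$.
\end{theorem}

The proof rests on a compactness property. Let $u_n=U+v_n$ with $\mathcal E(v_n)\to0$. Then any
sequence of translates of the $u_n$ has a subsequence that converges in $H^1_{loc}$ to an
equilibrium state.

Indeed, by Ekeland's variational principle \cite{ekeland} we may change $v_n$ by $o(1)$ in $H^1$,
without raising $\mathcal E$, so that $\Delta u_n-V'(|u_n|^2)u_n\to0$ in $H^{-1}$. Test this
relation with $u_n$ times the fourth power of a cutoff. The sextic term absorbs the lower-order
terms, so $u_n$ is bounded in $H^1$ on unit discs, uniformly in their centers. Rellich's theorem
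and the same relation then give strong local convergence of a subsequence of translates. A
compactly supported change lowers the energy of $u_n$ by at most $\mathcal E(v_n)$, so the limit
is an equilibrium state.

Theorem~\ref{t2} also provides $\epsilon_1>0$ with the following two properties.
\begin{itemize}
\item[(a)] An equilibrium state with $\mathcal D_{\mathbf 0}\le\epsilon_1$ has the form
$e^{i\alpha}U(\cdot-\mathbf b)$. The reason is that $\int_{B_1}\det\nabla u$ is positive for $U$,
and nonpositive for constants, interfaces and antivortices.
\item[(b)] An equilibrium state that is within $\epsilon_1$ of some constant of modulus
$\sqrt\ell$ on every unit disc is itself such a constant. The reason is that every other state
contains a vortex core or a region of vacuum.
\end{itemize}

Suppose that Theorem~\ref{t3} fails for some $\epsilon\le\epsilon_1/2$. The function
$\mathcal D(u(t))$ is continuous and $\mathcal E$ is conserved. So there are fields $u_n=U+v_n$
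with $\mathcal E(v_n)\to0$ and $\mathcal D(u_n)=\epsilon$. Choose $\mathbf y_n$ with
$\mathcal D_{\mathbf y_n}(u_n)\le2\epsilon$. By compactness and (a), a subsequence of
$u_n(\cdot+\mathbf y_n)$ converges to some $e^{i\alpha}U(\cdot-\mathbf b)$. Since
$\mathcal D_{\mathbf y_n+\mathbf b}(u_n)\ge\epsilon$, there are points $\mathbf x_n$ with
\begin{equation}\label{bad}
\min_\alpha\|u_n-e^{i\alpha}U(\cdot-\mathbf y_n-\mathbf b)\|_{\mathbf x_n}\ge\epsilon/2 ,
\end{equation}
and the convergence just obtained forces $|\mathbf x_n-\mathbf y_n|\to\infty$.

Seen from $\mathbf x_n$, the vortices centered at $\mathbf y_n$ and at $\mathbf y_n+\mathbf b$
converge along a subsequence to constants of modulus $\sqrt\ell$. By compactness, (b) and
$\mathcal D_{\mathbf y_n}(u_n)\le\epsilon_1$, so does $u_n(\cdot+\mathbf x_n)$. This contradicts
\eqref{bad} and proves Theorem~\ref{t3}.

\section{Conclusions}

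The gas-liquid transition proposed in Ref.~\cite{novoa08} holds among all complex fields on the
plane, and the equilibrium states are now known for every chemical potential. Whenever the liquid
is an equilibrium phase, it supports exactly one stationary vortex of unit charge and finite
potential energy, up to symmetries. That vortex minimizes the grand potential and is dynamically
stable, although its core has negative compressibility. A second vortex appears as soon as the
liquid becomes metastable. These results concern the conservative equation. They do not describe
the relaxation under gain and loss simulated in Ref.~\cite{novoa08}, for which a rigorous theory
is still needed.

\end{document}
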